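\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,times}
\usepackage[T1]{fontenc}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{conv}{Convention}
\newtheorem*{rem}{Remark}
\newtheorem*{quest}{Questions}

\def\La{\mathbf\Lambda}
\def\hn{\mathbb H^n}
\def\sph{\mathbb S^{n-1}}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\eps{\varepsilon}
\def\cA{\mathcal A}
\def\cO{\mathcal O}
\def\cV{\mathcal V}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\cZ{\mathcal Z}
\def\bb{\mathbf b}
\def\ip#1#2{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Isom}{Isom}

\title[Cocompactness outside the limit set]{Cocompactness outside the limit set and totally degenerate subgroups of hyperbolic lattices}
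\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F65, 20F67; Secondary 30F40, 22E40}
\keywords{relatively hyperbolic group, dynamical quasiconvexity, totally degenerate Kleinian group, arithmetic lattice, algebraic fibering}

\begin{document}

\begin{abstract}
Let $G$ be a finitely generated relatively hyperbolic group with boundary $T$. Gerasimov and Potyagailo characterized the subgroups $H$ acting cocompactly on $(T\sqcup G)\setminus\La H$ by a quasiconvexity condition, and asked whether cocompactness on $T\setminus\La H$ suffices. We extend their theorem to an exact criterion for cocompactness on $T\setminus\La H$. The criterion allows one further, non-quasiconvex, case.

We then show that this case occurs in lattices. For every $n\geq4$, every uniform arithmetic lattice of simplest type in $\Isom\hn$ contains a finitely generated geometrically infinite subgroup which acts cocompactly on its non-empty domain of discontinuity. This answers both questions of Gerasimov and Potyagailo and gives totally degenerate Kleinian groups in all higher dimensions. The bound $n\geq4$ is sharp.
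\end{abstract}
\maketitle

\section{Introduction}

\subsection{Results and history}
Let a finitely generated group $G$ act on an infinite compactum $T$, properly on distinct triples and cocompactly on distinct pairs, with limit set $\La G=T$. Such an action is called \emph{3-discontinuous} and \emph{2-cocompact}. In other words, $G$ is a non-elementary relatively hyperbolic group and $T$ is its Bowditch boundary \cite{Ge09,Ya04}. The boundary compactifies the group, and we write $X=T\sqcup G$.

Gerasimov and Potyagailo proved two theorems about a subgroup $H<G$. The first identifies relative quasiconvexity with Bowditch's \emph{dynamical quasiconvexity}: for every $\eps>0$, only finitely many cosets $gH$ satisfy $\diam g\La H\geq\eps$ \cite[Theorem A]{GP}. The second says that $(X\setminus\La H)/H$ is compact exactly when $H$ is quasiconvex in the Cayley graph and meets each maximal parabolic subgroup in a finite or a finite index subgroup \cite[Theorem B]{GP}.

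The space $X$ in the second theorem contains the group itself, and one would like a statement about the boundary alone. Cocompactness on $T\setminus\La H$ implies cocompactness on $X\setminus\La H$ under the extra hypothesis that $H$ is \emph{dynamically bounded}, that is, $T$ is not a Hausdorff limit of translates of $\La H$ (\cite[Proposition 9.1.3]{GP}; see also \cite[Lemma 5.11]{GP2}). Two questions about finitely generated subgroups with $\La H\ne T$ are left open in \cite[Section 9]{GP}.
\begin{itemize}
\item[1)] Does the implication hold without this hypothesis?
\item[2)] Can the hypothesis fail, in particular when $G$ is a geometrically finite Kleinian group?
\end{itemize}

Our first result describes cocompactness on $T\setminus\La H$ with no such hypothesis. Call a subset of $T$ \emph{$\eps$-intermediate} if it has diameter at least $\eps$ and misses an open ball of radius $\eps$. Call $H$ \emph{dynamically dichotomic} if, for every $\eps>0$, the set $g\La H$ is $\eps$-intermediate for only finitely many cosets $gH$. When $\La H\neq T$, a subgroup is dynamically quasiconvex if and only if it is both dynamically dichotomic and dynamically bounded.

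\begin{thmA}
Let $G$, $T$, $X$ be as above and let $H<G$ be any subgroup with $|\La H|\geq2$. The following are equivalent:
\begin{itemize}
\item[$\mathsf a$:] the space $(T\setminus\La H)/H$ is compact;
\item[$\mathsf b$:] $H$ is dynamically dichotomic, and $\inf\{\diam u\La H:u\in\St_Gp\}>0$ for every parabolic point $p$ of $G$ lying in $\La H$;
\item[$\mathsf c$:] there is an $H$-invariant set $D\subset G$, accumulating only on $\La H$, such that $H\backslash D$ has finite edge boundary in the Schreier graph $H\backslash G$ and $(X\setminus(\La H\cup D))/H$ is compact.
\end{itemize}
If these conditions hold and $\La H\ne T$, then exactly one of the following occurs:
\begin{itemize}
\item[(i)] $(X\setminus\La H)/H$ is compact;
\item[(ii)] $H$ is not dynamically bounded, and $H\backslash G$ has more than one end.
\end{itemize}
\end{thmA}

Case (i) is the case treated in \cite[Theorem B]{GP}. A Schreier graph of a group with Kazhdan's property (T) has at most one end \cite{NR98}. Hence:

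\begin{cor}
If $G$ has property {\rm(T)}, $|\La H|\geq2$ and $\La H\neq T$, then the conditions of \cite[Theorem B]{GP} are equivalent to the compactness of $(T\setminus\La H)/H$.
\end{cor}

The main problem is whether case (ii) occurs for finitely generated $H$, above all when $G$ is a lattice in $\Isom\hn$ and $T=\sph$. As in \cite{GP}, we call a discrete group $H<\Isom\hn$ \emph{totally degenerate} if it is finitely generated, geometrically infinite, and acts cocompactly on the non-empty set $\sph\setminus\La H$. For $n=2$ there are no such groups. For $n=3$ they were found by Bers \cite{Be70}, but none lies in a lattice, by tameness \cite{Ag04,CG06} and the covering theorem of Thurston and Canary \cite{Ca96}. For $n\geq4$ their existence, inside a lattice or not, is recorded as unknown in \cite{GP}.

\begin{thmB}
Let $n\geq4$ and let $\Gamma<\Isom\hn$ be a uniform arithmetic lattice of simplest type. Then $\Gamma$ contains a finitely generated subgroup $H$ such that
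\begin{itemize}
\item[1)] $\sph\setminus\La H$ is non-empty and $(\sph\setminus\La H)/H$ is compact;
\item[2)] for some $t\in\Gamma$ the sets $t^{-i}\La H$ converge to $\sph$ as $i\to+\infty$.
\end{itemize}
In particular $H$ is totally degenerate, and it is neither quasiconvex nor dynamically bounded in $\Gamma$.
\end{thmB}

Such lattices exist in every dimension. So the answer to the first question is negative and the answer to the second is positive. Moreover, a lattice of $\Isom\hn$ can contain a totally degenerate group if and only if $n\geq4$. The proof also gives the following.

\medskip
\noindent\textbf{Proposition (\ref{hnn}).} \emph{Every lattice as in Theorem B has a finite index subgroup which is a strictly ascending HNN extension of a finitely generated group.}
\medskip

Let us mention the closest earlier work. Geometrically infinite groups in higher dimensions have been assembled from fibered $3$-manifolds since the work of Kapovich and Potyagailo \cite{KP91}; see the survey \cite{Ka07}. In their example the quotient of the domain of discontinuity is non-compact. Chang, Qing and Yang \cite{CQY} proved that if this quotient is compact and non-empty and the limit set has Hausdorff dimension less than $n-1$, then the group is geometrically finite. Theorem B shows that their dimension hypothesis is needed for every $n\geq4$, even for finitely generated groups.

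Kleinian groups conjugate to proper subgroups of themselves were studied in \cite{OP98}. A finitely generated free example inside a convex cocompact group is constructed in the recent preprint \cite{CC26}. This also bears on the second question, because $tFt^{-1}\subset F$ forces the sets $t^{-i}\La F$ to converge to the limit set of $\langle F,t\rangle$. An ascending HNN extension of a free group has cohomological dimension at most two, however, so it is not a lattice in our range of dimensions.

Our construction borrows several ideas. Separating hyperplanes by congruences goes back to Millson \cite{Mi76}. Finite generation is proved by pushing edges across squares, as in Bestvina--Brady Morse theory \cite{BB97}. The deep inputs are the theorems of Bergeron, Haglund and Wise on special groups and Kielak's fibering theorem. They are stated in \ref{quoted}.

\subsection{The structure of the paper}
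Theorem A is proved in Section 2. The remaining sections prove Theorem B and do not depend on it.

In Section 3 we cut $\hn$ into chambers by two sparse orthogonal families of hyperplanes. Every chamber contains a connected system of further hyperplanes which avoid the cuts. In Section 4 we assign integer heights to the facets of the chambers. In Section 5 we extend the heights to a character which has finitely generated kernel on the stabilizer of each chamber. This is where $n\geq4$ is essential.

In Section 6 we glue the resulting infinite cyclic covers of the chambers. High facets are glued by one rule, low facets by another, and finitely many facets in between are left free. The pattern of heights makes the fundamental group finitely generated, while the free facets form a compact non-empty boundary.

\section{Cocompactness on the boundary}

\subsection{Notations and definitions}
In this section $G,T,X,H$ are as in Theorem A and $\Omega=T\setminus\La H$. The space $T$ is perfect and metrizable, and we fix a metric $d$ on it. We use the following facts \cite{Bo99,Ge09,Tu98}.

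Every sequence of distinct elements of $G$ has a subsequence $(g_i)$ with an \emph{attractor} $a\in T$ and a \emph{repeller} $r\in T$. This means that $g_i\to a$ locally uniformly on $T\setminus\{r\}$ and $g_i^{-1}\to r$ locally uniformly on $T\setminus\{a\}$. In this case $g_is\to a$ in $X$ for every $s\in G$. If moreover $g_ir$ stays away from $a$, then $r$ is conical. A conical point is never parabolic. The group $H$ acts properly on $X\setminus\La H$.

\subsection{Translates of the limit set}
The next lemma is a variant of the argument for \cite[Proposition 9.1.3]{GP}.

\begin{lemma}\label{escape}
Suppose that $\Omega/H$ is compact. Let the cosets $Hg_i$ be distinct, and let all the sets $g_i^{-1}\La H$ miss a non-empty open set $U\subset T$. After passing to a subsequence and changing each $g_i$ within $Hg_i$, the sequence $(g_i)$ has an attractor in $\Omega$, and $g_i^{-1}\La H$ converges to its repeller.
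\end{lemma}

\begin{proof}
Fix $x\in U$ and a compact set $E\subset\Omega$ with $HE=\Omega$. Since $g_ix\in\Omega$, we may assume that $g_ix\in E$. Pass to a subsequence with attractor $a$ and repeller $r$. There is a point $z\in\La H\setminus\{a\}$. As $g_i^{-1}z\to r$ and $g_i^{-1}z\notin U$, we have $r\neq x$. Hence $a=\lim g_ix\in E$. So $g_i^{-1}\to r$ uniformly on $\La H$.
\end{proof}

\subsection{Implications `$\mathsf{a\Rightarrow b}$' and `$\mathsf{a\Leftrightarrow c}$'}
Assume $\mathsf a$. If infinitely many cosets gave $\eps$-intermediate translates, infinitely many of these would miss a common open set. This contradicts \ref{escape}, so $H$ is dynamically dichotomic.

Let $p\in\La H$ be parabolic, and suppose that $\diam u_i^{-1}\La H\to0$ with $u_i\in\St_Gp$. These sets contain $p$, so they converge to $p$. Their diameters are positive, so we may take the cosets $Hu_i$ distinct. By \ref{escape}, some sequence $g_i\in Hu_i$ has repeller $p$ and an attractor in $\Omega$. But $g_ip\in\La H$, so $p$ is conical. This contradiction proves $\mathsf b$.

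Still assuming $\mathsf a$, let $E'$ be a compact neighborhood of the above set $E$ in $X\setminus\La H$, and put $D=G\setminus HE'$. Then $X\setminus(\La H\cup D)=HE'$ is $H$-cocompact. It is a neighborhood of $\Omega$, so $D$ accumulates only on $\La H$. If the edge boundary of $H\backslash D$ were infinite, there would be a generator $s$ of $G$ and distinct $g_i\in E'\cap G$ with $g_is\in D$. A subsequence of $(g_i)$ converges to a point of $\Omega$, and $(g_is)$ has the same limit. This is impossible, so $\mathsf c$ holds. Conversely $\mathsf c$ implies $\mathsf a$, since $\Omega$ is closed and invariant in $X\setminus(\La H\cup D)$.

We now prove the last assertion of the theorem. Let $\Omega\ne\varnothing$ and let $D$ be as in $\mathsf c$. If $H\backslash D$ is finite then (i) holds. Suppose that it is infinite. Its complement in $H\backslash G$ is infinite too, because $G$ is dense in $X$ while $D$ and each coset $Hg$ accumulate only on $\La H$. So $H\backslash G$ has more than one end. Take $g_i\in D$ in distinct cosets. No sequence in $D$ has an attractor in $\Omega$, so \ref{escape} gives $g_i^{-1}\La H\to T$. Thus (ii) holds.

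Finally, under (i) any sequence of distinct cosets $Hg_i$ has representatives subconverging to a point of $\Omega$, and then $g_i^{-1}\La H$ subconverges to a point. So (i) and (ii) exclude each other.

\subsection{Implication `$\mathsf{b\Rightarrow a}$'}
By \cite{Ge09,Ya04,Bo12}, $G$ acts properly and isometrically on a proper geodesic hyperbolic space with boundary $T$. There is an invariant family of disjoint horoballs centered at the parabolic points, with finitely many orbits, such that $G$ acts cocompactly outside their interiors. The stabilizer of a horoball acts cocompactly on its frontier, and it is finitely generated \cite{Os06}. Fix a base point $o$.

Assume $\mathsf b$ and suppose that $\Omega/H$ is not compact. For compact $E\subset\Omega$ the set $HE$ is closed in $\Omega$, and non-parabolic points are dense in $T$. So there are non-parabolic points $x_i\in\Omega$ such that each set $HE$ contains only finitely many of them.

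On the union of the geodesic lines with both ends in $\La H$, choose a point $y_i$ which minimizes a Busemann function at $x_i$ up to an error $1$. Let $\ell_i$ be such a line through $y_i$. By thinness of ideal triangles, every line from $x_i$ to a point of $\La H$ passes at uniformly bounded distance from $y_i$. After passing to a subsequence there are two cases.

\emph{Case 1: $y_i$ is at bounded distance from $g_io$ for some $g_i\in G$.} The ends of a line passing near $o$ are uniformly separated in $T$. So for some $\eps>0$
$$\diam g_i^{-1}\La H\geq\eps,\qquad d(g_i^{-1}x_i,\,g_i^{-1}\La H)\geq\eps .$$
As $H$ is dynamically dichotomic, we may assume that $g_i=h_ig$ with $h_i\in H$. Then the points $h_i^{-1}x_i$ lie in the compact subset $g\{x:d(x,g^{-1}\La H)\geq\eps\}$ of $\Omega$. This contradicts the choice of $x_i$.

\emph{Case 2: the distance from $y_i$ to $Go$ tends to infinity.} We may choose $g_i$ so that the points $g_i^{-1}y_i$ lie in one horoball, with center $p$ and stabilizer $P$. Put $Z_i=g_i^{-1}\La H$. A ray from $g_i^{-1}y_i$ to $g_i^{-1}x_i\neq p$ leaves the horoball. Changing $g_i$ within $g_iP$, we may assume that it does so at bounded distance from $o$. Every line from $g_i^{-1}x_i$ to $Z_i$ then passes first near $o$ and afterwards near the distant point $g_i^{-1}y_i$. Hence $\diam Z_i\to0$.

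The line $g_i^{-1}\ell_i$ also leaves the horoball. So there are $\eps>0$ and $u_i\in P$ with $\diam u_iZ_i\geq\eps$. Fix a finite symmetric generating set of $P$. Decrease $\eps$ so that the image under a generator of any set of diameter less than $\eps$ misses a ball of radius $\eps$. Now take $u_i$ of minimal word length subject to $\diam u_iZ_i\geq\eps$. For large $i$ we have $u_i\neq1$, and by minimality $u_iZ_i$ is $\eps$-intermediate. So we may assume that $u_iZ_i=g^{-1}\La H$ for a fixed $g$.

The points $u_ig_i^{-1}y_i$ go to infinity inside the horoball, so they converge to $p$. They lie on lines with ends in $g^{-1}\La H$, whence $gp\in\La H$. But $gu_i^{-1}g^{-1}\in\St_G(gp)$, and the diameter of $gu_i^{-1}g^{-1}\La H=gZ_i$ tends to zero. This contradicts $\mathsf b$. Theorem A is proved.\qed

\section{Sparse arrangements of hyperplanes}

\subsection{Cells}\label{cells}
From now on $n\geq4$ and $d$ is the distance in $\hn$.

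\begin{conv}
We fix the following constants, which depend only on $n$.
\begin{itemize}
\item $R\geq1$ and $L_0$ are such that every unit speed path $\gamma$ satisfying $|s-s'|\leq5\,d(\gamma(s),\gamma(s'))$ for $|s-s'|\leq L_0$ is within Hausdorff distance $R$ of the segment joining its endpoints. They exist by the stability of local quasigeodesics \cite[Chapter 3]{CDP}.
\item $\eps\in(0,1/4]$ is such that for any four unit vectors $\eta_k\in\mathbb R^n$ some unit vector $\nu$ satisfies $|\nu\cdot\eta_k|\geq4\eps$ for all $k$. It exists by compactness.
\item $\rho\geq1$ satisfies $2\eps\cosh\rho>\cosh R$, and $L=\max\{L_0,10R,\rho\}$.
\end{itemize}
\end{conv}

\begin{defn}
A \emph{sparse arrangement} is a family of hyperplanes of $\hn$, called \emph{walls}, each of type $1$ or $2$, such that any two distinct walls at distance at most $10L$ have different types and meet orthogonally.
\end{defn}

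Such a family is locally finite and has no triple intersections. It decomposes $\hn$ into closed convex \emph{cells}. These are the \emph{chambers}, of dimension $n$, the \emph{sectors}, of dimension $n-1$, and the \emph{ridges}, which are the intersections of two walls. Each cell is an intersection of closed half-spaces bounded by walls. A ridge lies in four sectors and four chambers. Distinct ridges are more than $10L$ apart.

A \emph{subcomplex} is a union of cells. We denote by $\cZ$ the connected graph whose vertices are the chambers and whose edges are the sectors. It has no loops or multiple edges.

\begin{lemma}\label{local}
If $d(x,y)\leq L$, there is a point $z$ with $d(x,z)\leq2d(x,y)$ which belongs to every cell containing $x$ or $y$.
\end{lemma}

\begin{proof}
At most two walls meet the ball of radius $2L$ about $x$, and if there are two they are orthogonal. Let $z$ be the projection of $x$ to the intersection of the walls meeting $[x,y]$; if there are none, let $z=x$. Then $d(x,z)\leq2d(x,y)$.

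A wall $W'$ missing $[x,y]$ also misses $[x,z]$. Otherwise exactly one wall $W$ meets $[x,y]$, both $W'$ and $[x,z]$ are orthogonal to $W$, and so $x\in W'$, which is absurd. Thus $z$ lies on the walls meeting $[x,y]$, and on the same side as $x$ and $y$ of all other walls.
\end{proof}

In particular, distinct components of a subcomplex are more than $L$ apart.

\subsection{Quasiconvexity of subcomplexes}

\begin{prop}\label{qc}
Let $Y$ be a connected subcomplex. Then every segment with endpoints in $Y$ lies in the closed $R$-neighborhood of $Y$. Moreover, $Y\cap Y'$ is connected for every convex subcomplex $Y'$.
\end{prop}

\begin{proof}
By \ref{local}, two points of a subcomplex at distance $\delta\leq L$ are joined in it by a path of length at most $5\delta$. So a shortest path in $Y$ satisfies the condition defining $R$. This gives the first claim.

Let $x,y\in Y\cap Y'$. Each point of $[x,y]\subset Y'$ is within $R$ of $Y$, hence within $2R$ of $Y\cap Y'$ by \ref{local}. So $x$ and $y$ are joined by a chain of points of the subcomplex $Y\cap Y'$ with steps at most $5R\leq L$. Such a chain lies in one component.
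\end{proof}

\begin{prop}\label{forest}
{\rm1)} The incidence graph of sectors and ridges is a forest. So is the graph whose vertices are the walls and whose edges are the ridges.

{\rm2)} Every simple cycle without chords in $\cZ$ is the $4$-cycle around a ridge.
\end{prop}

\begin{proof}
1) Let $Y'$ be a sector, respectively a wall, on a simple cycle. The union $Y$ of the other sectors, respectively walls, of the cycle is connected. But $Y\cap Y'$ is a union of at least two ridges, contrary to \ref{qc}.

2) Let $C$ be a vertex of the cycle and let $e,e'$ be the adjacent edges. The union of the other chambers of the cycle is connected. As there are no chords, it meets $C$ in the union of $e$, $e'$ and some ridges. This set is connected by \ref{qc}, so $e$ and $e'$ share a ridge. We obtain a closed walk in the incidence forest which visits each of its sectors only once. In a forest, the ridges before and after such a visit must coincide. Hence all edges of the cycle contain the same ridge.
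\end{proof}

\begin{lemma}\label{core}
For each chamber $C$, the set $C_\rho$ of points of $C$ at distance at least $\rho$ from all walls is non-empty and connected.
\end{lemma}

\begin{proof}
Define a continuous map $\phi_i:C\to\hn$ as follows. A point at distance less than $\rho$ from a wall $W$ of type $i$ is moved along the perpendicular to $W$, on the side of $C$, until its distance from $W$ is $\rho$. The other points are fixed. During this motion the signed distance to a wall orthogonal to $W$ keeps its sign and does not decrease in absolute value. All remaining walls stay farther than $\rho$. So $\phi_i(C)\subset C$, and $\phi_2\phi_1$ retracts $C$ onto $C_\rho$.
\end{proof}

\subsection{Arithmetic arrangements}
Let $\Gamma$ be a uniform arithmetic lattice of simplest type. This means the following. There is a totally real number field $k\subset\mathbb R$, with ring of integers $\cO$, and a diagonal quadratic form $q$ with coefficients in $\cO$. The form is anisotropic over $k$, has signature $(n,1)$, and is positive definite at the other real places. Up to conjugation, $\Gamma$ is commensurable with the group $\Gamma_0$ of isometries of the hyperboloid $\hn\subset\{q=-1\}$ which preserve $M=\cO^{n+1}$.

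Let $\ip\cdot\cdot$ be the bilinear form of $q$, and let $M^*=\{v:\ip vM\subset\cO\}$. Let $\bb_0,\dots,\bb_n$ be the standard basis, with $q(\bb_0)<0$. Denote by $\Gamma(m)<\Gamma_0$ the principal congruence subgroup of level $m$. It acts trivially on $M^*/mM^*$.

We will often use the following standard fact. An invariant locally finite family of closed sets has finitely many orbits under a uniform lattice, and the stabilizer of each member acts on it cocompactly.

\begin{prop}\label{arr}
There are a torsion-free finite index subgroup $\Gamma_1<\Gamma\cap\Gamma_0$, a sparse arrangement having a ridge, and a locally finite family $\cA$ of hyperplanes, with the following properties.
\begin{itemize}
\item[1)] The walls are the hyperplanes $v^\perp$ for $v$ in two $\Gamma_1$-invariant sets $\cV_1,\cV_2\subset M^*$, one for each type. Each wall $W$ comes from exactly one such vector $v_W$.
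\item[2)] $\cA$ is $\Gamma_1$-invariant, and its members are at distance more than $R$ from every wall.
\item[3)] Let $x$ be at distance at least $\rho$ from all walls, and let $\ell_1,\ell_2$ be lines at distance less than $\eps$ from $x$. Then some $A\in\cA$ with $d(x,A)<\eps$ meets both lines.
\end{itemize}
\end{prop}

\begin{proof}
For spacelike vectors $v,w$ and $r\geq0$ we have
\begin{equation}\label{dist}
d(v^\perp,w^\perp)\leq r\iff|\ip vw|\leq\cosh r\,\sqrt{q(v)q(w)} .
\end{equation}
The other Galois conjugates of $\ip vw$ are bounded in terms of $q(v)$ and $q(w)$ by the Cauchy--Schwarz inequality. Fix a fractional ideal $\mathfrak a\supset\cO$ containing $\ip{M^*}{M^*}$. It follows that:
\begin{itemize}
\item[$(*)$] if $v,w\in M^*$ have prescribed positive values of $q$ and $d(v^\perp,w^\perp)\leq r$, then $\ip vw$ belongs to a finite subset of $\mathfrak a$ depending only on these values and $r$.
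\end{itemize}

\emph{Step 1: boxes.} Fix a $\Z$-basis of $M$. A \emph{box} is a translate in $M$ of the set of vectors with all coordinates in $\{0,\dots,5\}$. A subgroup of odd prime index contains at most a third of a box, a subgroup of index two contains half of it, and two subgroups of index two cover at most three quarters. So two proper subgroups never cover a box. In other words, if a box is divided into two parts, one of them generates the additive group $M$.

For $x\in\hn$ let $\|u\|_x^2=q(u)+2\ip ux^2$. This is a Euclidean norm, and $|\ip u{u'}|\leq\|u\|_x\|u'\|_x$. Say that a box is \emph{close} to a unit tangent vector $\nu$ at $x$ if all its vectors $w$ are spacelike and $\hat w=w/\sqrt{q(w)}$ satisfies $\|\hat w-\nu\|_x<\eps$. A box translated far enough in a rational direction near $\nu$ is close to $\nu$, and closeness is an open condition on $(x,\nu)$.

Fix a compact set $\Pi$ with $\Gamma_0\Pi=\hn$. By compactness there are finitely many boxes of spacelike vectors such that each unit tangent vector at a point of $\Pi$ has one of them close to it. Let $\Phi$ be their union. The family $\{w^\perp:w\in\Gamma_0\Phi\}$ is locally finite, since the vectors $w$ with $w^\perp$ meeting a given compact set have all their conjugates bounded.

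\emph{Step 2: the walls.} By $(*)$ there is a finite set $S=-S\subset\cO$ which contains $\ip vw$ whenever $v\in M^*$, $q(v)\in\{q(\bb_1),q(\bb_2)\}$, $w\in\Phi$ and $d(v^\perp,w^\perp)\leq R$. Choose $N$ such that, for every $\Phi'\subset\Phi$ generating $M$, each $\bb_m$ is a sum of at most $N$ vectors of $\pm\Phi'$. Let $U$ be the finite set of $u\in M^*$ for which every $\ip u{\bb_m}$ is a sum of at most $N$ elements of $S$. Choose $L_1\geq10L$ such that $d(x,u^\perp)\leq L_1$ for all $x\in\Pi$ and all spacelike $u\in U$.

Now take a large prime $p$. All the above choices are independent of $p$. We will use several times that elements of a fixed finite subset of $\mathfrak a$ which are congruent modulo $p\mathfrak a$ are equal once $p$ is large. Put
$$\cV_i=\{v\in\bb_i+pM^*:q(v)=q(\bb_i)\}\quad(i=1,2),\qquad\Gamma_1=\Gamma\cap\Gamma(p).$$
The group $\Gamma_1$ is torsion-free for large $p$, and it preserves each $\cV_i$.

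Let $v\in\cV_i$ and $v'\in\cV_j$ satisfy $d(v^\perp,v'^\perp)\leq2L_1$. Then $\ip v{v'}\equiv\ip{\bb_i}{\bb_j}$ modulo $p\mathfrak a$, so $\ip v{v'}=\ip{\bb_i}{\bb_j}$ by $(*)$. If $i\neq j$ the hyperplanes are orthogonal. If $i=j$ then $q(v-v')=0$, so $v=v'$ by anisotropy. Thus we have a sparse arrangement satisfying 1), with the ridge $\bb_1^\perp\cap\bb_2^\perp$. Moreover, a ball of radius $L_1$ meets at most two walls.

Let $\cA$ consist of those $w^\perp$, $w\in\Gamma_0\Phi$, which are at distance more than $R$ from every wall. Then 2) holds.

\emph{Step 3: the nearby walls.} Let $x,\ell_1,\ell_2$ be as in 3). Move the whole picture by an element of $\Gamma_0$ so that $x\in\Pi$. This only replaces $\bb_i$ in the definition of $\cV_i$ by a vector $\bb_i'\in M$ with the same value of $q$.

A wall at distance $\delta\leq L_1$ from $x$ has a unit normal $\hat v=\cosh\delta\cdot\eta\pm\sinh\delta\cdot x$, where $\eta$ is a unit tangent vector at $x$. There are at most two such walls. Let $x_k$ be the point of $\ell_k$ nearest to $x$. The unit tangent $\eta_k$ of $\ell_k$ at $x_k$ is orthogonal to $x$, so it is also a tangent vector at $x$. Choose a unit tangent vector $\nu$ at $x$ whose products with these at most four vectors have absolute value at least $4\eps$. Take one of our boxes close to $\nu$, and let $w$ belong to it.

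We have $|\ip{\hat w}x|<\eps$, so $d(x,w^\perp)<\eps$. Next,
$$|\ip{\hat w}{\eta_k}|>3\eps>\sinh2\eps>|\ip{\hat w}{x_k}| ,$$
so $w^\perp$ meets $\ell_k$. Finally $\|\hat v\|_x\leq2\cosh\delta$, and therefore
$$|\ip{\hat w}{\hat v}|\geq2\eps\cosh\delta\geq2\eps\cosh\rho>\cosh R .$$
Thus $w^\perp$ is at distance more than $R$ from all walls passing within $L_1$ of $x$.

\emph{Step 4: the distant walls.} It remains to see that $w^\perp\in\cA$ for some $w$ in the box. Suppose not. By Step 1 there are a type $i$ and a subset $\Phi'$ of the box generating $M$ such that, for each $w\in\Phi'$, some $v_w\in\cV_i$ satisfies $d(v_w^\perp,w^\perp)\leq R$. Then
$$\ip{\bb_i'}w\equiv\ip{v_w}w\in S\pmod{p\cO}\qquad(w\in\Phi').$$
Write each $\bb_m$ as a sum of vectors of $\pm\Phi'$. This gives $u\in U$ with $u-\bb_i'\in pM^*$.

Now $q(u)\equiv q(\bb_i)$ and $\ip uw\equiv\ip{v_w}w$ modulo $p\mathfrak a$. All these numbers lie in a finite set independent of $p$ and $x$, so the congruences are equalities. The first shows that $u\in\cV_i$, so $u^\perp$ is a wall passing within $L_1$ of $x$. The second and \eqref{dist} give $d(u^\perp,w^\perp)\leq R$ for $w\in\Phi'$. This contradicts Step 3.
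\end{proof}

We fix these objects for the rest of the paper. Regard $\cA$ as a graph in which two hyperplanes are adjacent if they intersect.

\begin{prop}\label{system}
For each chamber $C$ there is a component $\cA_C$ of the graph $\cA$ which is invariant under $\St_{\Gamma_1}C$ and consists of hyperplanes contained in the interior of $C$.
\end{prop}

\begin{proof}
For $x\in C_\rho$ consider the hyperplanes $A\in\cA$ with $d(x,A)<\eps$. By \ref{arr}.3 there is at least one, and any two are met by a third. So they determine a component of $\cA$. It depends on $x$ in a locally constant way, so by \ref{core} it depends only on $C$. Its union is connected, misses the walls and meets $C$.
\end{proof}

\section{Heights}

\subsection{Height functions}\label{pattern}
Let $B'$ be a union of components of the union of all walls. Suppose that each wall in $B'$ is cooriented, not necessarily by $v_W$. For a ridge $r=W_1\cap W_2$ in $B'$, denote by $e_k$ and $f_k$ the two sectors of $W_k$ containing $r$. We take $e_k$ on the negative side of the other wall and $f_k$ on its positive side. The numbering of the two walls need not agree with their types.

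\begin{defn}
An integer valued function $h$ on the sectors of $B'$ is a \emph{height function} if the following hold.
\begin{itemize}
\item[(H1)] At each ridge, for a suitable numbering and up to adding a common constant,
$$(h(e_1),h(e_2),h(f_1),h(f_2))=(0,0,0,0)\quad\text{or}\quad(2,0,1,0).$$
In the second case the ridge is \emph{steep}, $e_1$ is its \emph{top} and $e_2$ is its \emph{bottom}.
\item[(H2)] Every sector is the top of some steep ridge and the bottom of some steep ridge.
\end{itemize}
\end{defn}

\begin{rem}
In both quadruples the minimum is attained at least twice. Adding $1$ to the last two entries gives $(0,0,1,1)$ and $(2,0,2,1)$, in which the maximum is attained at least twice. This will keep the limit set of our group proper. On the other hand, the top is the only maximum of $(2,0,1,0)$ and the bottom is the only minimum of $(2,0,2,1)$. This will make the group finitely generated.
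\end{rem}

\subsection{Existence}
Fix a component $B$ of the union of the walls which contains a ridge.

\begin{prop}\label{heights}
There are a finite index subgroup $K_0<\St_{\Gamma_1}B$, a $K_0$-invariant coorientation of the walls of $B$, a homomorphism $\chi_0:K_0\to\Z$ and a height function $h_0$ on $B$ such that $h_0(ge)=h_0(e)+\chi_0(g)$ for all $g\in K_0$.
\end{prop}

\begin{proof}
\emph{Step 1: each sector of $B$ contains infinitely many ridges.} Every wall $W\subset B$ contains a ridge, and its stabilizer acts cocompactly on it. So a sector cannot contain arbitrarily large balls of $W$. A sector with finitely many ridges would be obtained from $W$ by removing finitely many half-spaces at positive distance from each other. Their ideal boundaries are disjoint closed balls, which cannot cover the connected sphere $\partial W$. So the sector would contain a half-space of $W$, a contradiction.

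\emph{Step 2: private ridges.} Choose a sector in each of the finitely many $\St_{\Gamma_1}B$-orbits, and $16$ ridges in each chosen sector. A ridge is given by a pair in $\cV_1\times\cV_2$. Take $m$ such that distinct chosen ridges give distinct pairs modulo $mM^*$. The group $K_1=\St_{\Gamma_1}B\cap\Gamma(m)$ is normal in $\St_{\Gamma_1}B$. So every sector of $B$ contains $16$ pairwise $K_1$-inequivalent ridges.

A $K_1$-orbit of ridges is incident to at most four orbits of sectors. Hence any $s$ orbits of sectors are incident to at least $4s$ orbits of ridges. By Hall's marriage theorem we can assign to each orbit of sectors four incident orbits of ridges, no orbit being assigned twice.

For a representative $e$ of each orbit of sectors, choose one ridge $r\subset e$ from each of its four assigned orbits. Label these ridges by the four elements of $\{\pm1\}\times\{\text{top},\text{bottom}\}$. For $g\in K_1$ declare $ge$ to be the \emph{owner} of $gr$, and give $gr$ the label of $r$. The stabilizer of a ridge preserves each of its four sectors by \ref{arr}.1. So every ridge has at most one owner and one label.

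\emph{Step 3: coorientation.} We coorient each wall $W\subset B$ by $\sigma(W)v_W$, with signs $\sigma(W)=\pm1$ chosen as follows. Let the ridge $W\cap W'$ be owned by $e\subset W$. Let $s$ be the sign in its label, and let $\tau$ be the sign of $\ip\cdot{v_{W'}}$ on the interior of $e$. We require
$$\sigma(W)\sigma(W')=-s\tau .$$
For a ridge without an owner we require $\sigma(W)\sigma(W')=1$. The walls of $B$ form a tree by \ref{forest}, so these equations have exactly two solutions $\pm\sigma$. The equations are $K_1$-invariant. Hence $\sigma$ is invariant under a subgroup $K_0<K_1$ of index at most two.

Call an owned ridge \emph{active} if $s=\sigma(W)$. In this case $\sigma(W')\tau=-1$, so the owner lies on the negative side of $W'$. Every sector owns one active ridge labeled ``top'' and one labeled ``bottom''.

\emph{Step 4: heights.} At an active ridge $r$, number the walls so that the owner is $e_1$ if the label is ``top'' and $e_2$ if it is ``bottom''. Let $\omega(\cdot,r)$ take the values $2,0,1,0$ on $e_1,e_2,f_1,f_2$. At the other ridges put $\omega(\cdot,r)=0$. The incidence graph of sectors and ridges of $B$ is a tree. So there is an integer function $h_0$ on its vertices, unique up to a constant, with $h_0(e)-h_0(r)=\omega(e,r)$ whenever $r\subset e$. Its restriction to the sectors is a height function. Since $\omega$ is $K_0$-invariant, $h_0\circ g-h_0$ is a constant $\chi_0(g)$ for each $g\in K_0$, and $\chi_0$ is a homomorphism.
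\end{proof}

\section{Fibering of the chambers}

\subsection{Preliminary results}\label{quoted}
A homomorphism to $\Z$ is called \emph{fibered} if it is non-zero and has finitely generated kernel. We write $\widehat{\Q J}^\psi$ for the Novikov ring of $\psi:J\to\mathbb R$. It consists of the formal sums of elements of $J$ whose support meets each set $\{\psi\leq c\}$ in a finite set. We use the following published results.

\smallskip
\noindent\textbf{(F1)} \cite{BHW,HW08,HW12} \emph{A uniform arithmetic lattice of simplest type is virtually compact special. Each of its quasiconvex subgroups has a finite index subgroup which is a retract of a finite index subgroup of the lattice.}

\smallskip
\noindent\textbf{(F2)} \emph{Let $\Delta$ be a torsion-free hyperbolic virtually compact special group and let $K<\Delta$ be malnormal and quasiconvex. Let $J_1,\dots,J_s$ be quasiconvex subgroups meeting every conjugate of $K$ trivially. Then for some finite index normal subgroup $K'$ of $K$ the quotient $\Delta/\langle\!\langle K'\rangle\!\rangle$ is virtually compact special, and every $J_i$ injects into it.}

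\smallskip
Indeed, by Wise's malnormal special quotient theorem \cite{Wi21,AGM16}, the first conclusion holds whenever $K'$ lies in a certain finite index subgroup of $K$. The group $\Delta$ is hyperbolic relative to $K$ \cite[Theorem 7.11]{Bo12}. Each $J_i$ is undistorted, hence relatively quasiconvex \cite{Hr10}, and has no non-trivial parabolic elements. So by \cite[Proposition 4.4]{AGM09} the second conclusion holds whenever $K'$ misses a certain finite subset of $K\setminus\{1\}$. Both conditions can be met, as $K$ is residually finite.

\smallskip
\noindent\textbf{(F3)} \emph{Virtually special groups are virtually residually finite rationally solvable (RFRS)} \cite{Ag08}. \emph{Let $Q$ be a finitely generated RFRS group with Linnell skew field $\mathcal D(Q)$. Let $C_*$ be a chain complex of finitely generated free $\Q Q$-modules with $H_i(\mathcal D(Q)\otimes_{\Q Q}C_*)=0$ for $i\leq1$. Then there are a finite index subgroup $Q'<Q$ and a non-empty open set $V=-V\subset H^1(Q';\mathbb R)$ such that $H_i(\widehat{\Q Q'}^\psi\otimes_{\Q Q'}C_*)=0$ for all $i\leq1$ and $\psi\in V$} \cite[Theorem 5.2]{Ki20}.

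\smallskip
\noindent\textbf{(F4)} \emph{Let $J$ be finitely generated. A non-zero $\psi:J\to\Z$ is fibered if and only if $H_1(J;\widehat{\Q J}^{\pm\psi})=0$} (Sikorav; see \cite{Ki20} and \cite[Theorem 5.3]{Fi24}). \emph{If $\psi$ is fibered and $\chi_0:J\to\Z$ is arbitrary, then $\chi_0+N\psi$ is fibered for all large $N$} \cite[Theorems A and B]{BNS}.

\smallskip
Kielak's theorem applies to several subgroups at once.

\begin{lemma}\label{simult}
Let $\overline\Delta$ be a finitely generated virtually RFRS group. Let $\mathcal J$ be a finite union of conjugacy classes of infinite subgroups, each with a finite classifying space and with $b_1^{(2)}=0$. Then there are a finite index subgroup $Q'$ and $\psi:Q'\to\Z$ whose restriction to $Q'\cap J$ is fibered for every $J\in\mathcal J$.
\end{lemma}

\begin{proof}
Intersect everything with a finite index RFRS subgroup $Q$. The hypotheses persist, so we may assume that $\overline\Delta=Q$. Let $J_1,\dots,J_s$ represent the conjugacy classes, and let $C_*(J_k)$ be a finite free resolution of $\Q$ over $\Q J_k$. Put
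$$C_*=\bigoplus_k\Q Q\otimes_{\Q J_k}C_*(J_k).$$
The dimension of $H_i(\mathcal D(Q)\otimes C_*)$ is $\sum_kb_i^{(2)}(J_k)$, which is zero for $i\leq1$. Apply (F3), and let $\psi$ be a positive integral multiple of a rational point of $V$.

Over $\Q Q'$ the complex $C_*$ splits according to the double cosets $Q'gJ_k$. The summand of $Q'gJ_k$ is induced from a free resolution for $J'=Q'\cap gJ_kg^{-1}$. Hence $H_i(J';\widehat{\Q Q'}^{\pm\psi})=0$ for $i\leq1$. Restriction of supports to $J'$ shows that $\widehat{\Q J'}^{\pm\psi}$ is a direct summand of this coefficient module. So $H_i(J';\widehat{\Q J'}^{\pm\psi})=0$ for $i\leq1$. The case $i=0$ gives $\psi|_{J'}\neq0$, and the case $i=1$ with (F4) finishes the proof.
\end{proof}

\subsection{The character}

\begin{prop}\label{char}
There are a finite index subgroup $G<\Gamma_1$, a homomorphism $\chi:G\to\Z$, and a non-empty $G$-invariant union $B'$ of components of the union of the walls, with the following properties. Call a sector \emph{marked} if it lies in $B'$.
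\begin{itemize}
\item[1)] $B'$ has a $G$-invariant coorientation and a height function $h$ with $h(ge)=h(e)+\chi(g)$ for all $g\in G$.
\item[2)] $\chi$ is non-zero on the stabilizer of every unmarked sector.
\item[3)] $\chi$ is fibered on the stabilizer of every chamber.
\end{itemize}
\end{prop}

\begin{proof}
The group $K_0$ of \ref{heights} acts cocompactly on $B$, so it is quasiconvex by \ref{qc}. By (F1) some finite index subgroup $\Delta<\Gamma_1$ retracts onto a finite index subgroup $K<K_0$. The retraction has finite, hence trivial, kernel on $\St_\Delta B$. So $\St_\Delta B=K$. Use the retraction to extend $\chi_0|_K$ to $\Delta$, and put $B'=\Delta B$. The coorientation and the function $h_0$ extend equivariantly from $B$ to $B'$.

If a non-trivial element of $\Delta$ preserves a component of the union of the walls, its axis lies within $R$ of that component, by \ref{qc}. Distinct components are more than $2R$ apart, and the members of $\cA$ are more than $R$ away from the walls. So such an element preserves no other component and no member of $\cA$. In particular $K$ is malnormal in $\Delta$.

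Let $\mathcal J$ consist of the $\Delta$-conjugates of the following subgroups:
\begin{itemize}
\item the stabilizers of the hyperplanes $A\in\cA$;
\item for each orbit of intersecting pairs $A,A'\in\cA$, an infinite cyclic group preserving both hyperplanes of one pair;
\item for each orbit of unmarked sectors, an infinite cyclic group preserving one of them.
\end{itemize}
The cyclic groups exist because the stabilizers in question act cocompactly on unbounded sets. The groups of the first kind are fundamental groups of closed hyperbolic manifolds of dimension $n-1\geq3$, so they have $b_1^{(2)}=0$ \cite{Do79}. There are finitely many conjugacy classes in $\mathcal J$. Its members are quasiconvex, and by the previous paragraph they meet the conjugates of $K$ trivially.

By (F2) there is a virtually special quotient $\overline\Delta$ of $\Delta$ in which $K$ has finite image and all members of $\mathcal J$ inject. Apply \ref{simult} to their images and pull the result back. We obtain a finite index subgroup $G<\Delta$ and $\psi:G\to\Z$. This homomorphism is fibered on $G\cap J$ for each $J\in\mathcal J$, and it vanishes on the $G$-stabilizer of each component of $B'$. The groups $G\cap J$ form finitely many $G$-conjugacy classes. So by (F4), for large $N$ the homomorphism
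$$\chi=\chi_0+N\psi$$
is fibered on all of them. This gives 2).

Since $\psi$ vanishes on the stabilizers of the components $\beta$ of $B'$, we can choose integers $c(\beta)$ with $c(g\beta)=c(\beta)+N\psi(g)$ for $g\in G$. Put $h=h_0+c(\beta)$ on the sectors of $\beta$. This gives 1).

To prove 3), let $C$ be a chamber and put $N_C=\St_GC\cap\ker\chi$. An element of $G$ carrying one hyperplane of $\cA_C$ to another preserves $C$. So $\St_GC$ has finitely many orbits of vertices and edges in the connected graph $\cA_C$. The character $\chi$ is non-zero on all vertex and edge stabilizers. Hence $N_C$ also has finitely many orbits. Its vertex stabilizers $\St_GA\cap\ker\chi$ are finitely generated. A group acting on a connected graph with finite quotient and finitely generated vertex stabilizers is finitely generated. So $N_C$ is finitely generated.
\end{proof}

\section{Totally degenerate subgroups}

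\subsection{The gluing graph}
Fix $G,\chi,h$ as in \ref{char}. Let $\cX$ be the graph whose vertices are the pairs $(C,j)$, with $C$ a chamber and $j\in\Z$, and whose edges are as follows.

If an unmarked sector separates $C$ and $C'$, we join $(C,j)$ to $(C',j)$ for all $j$. Let $e$ be a marked sector, with $C$ on its negative side and $C'$ on its positive side. For $j\in\Z$ put $\lambda=h(e)-j$. We join
\begin{align*}
&(C,j)\ \text{ to }\ (C',j)&&\text{if }\lambda\geq2&&\text{(an \emph{upper} edge)},\\
&(C,j)\ \text{ to }\ (C',j-1)&&\text{if }\lambda\leq-2&&\text{(a \emph{lower} edge)}.
\end{align*}
The number $\lambda$ is the \emph{level} of the edge. The group $G$ acts on $\cX$ by $g(C,j)=(gC,j+\chi(g))$, preserving levels. The stabilizer of $(C,j)$ is the finitely generated group $N_C=\St_GC\cap\ker\chi$. Forgetting $j$ defines a projection $\cX\to\cZ$.

Let $(C,j)$ be a vertex and let $e\subset C$ be a marked sector, with $C$ on either side of it. The definition shows the following.
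\begin{itemize}
\item[$(**)$] An upper edge over $e$ at $(C,j)$ requires $h(e)-j\geq2$, and a lower one requires $h(e)-j\leq-1$. If there is no edge over $e$ at $(C,j)$, then $|h(e)-j|\leq1$.
\end{itemize}
In particular the projection is injective on the edges at each vertex.

\begin{lemma}\label{square}
If a path of three edges in $\cX$ projects onto three sides of the $4$-cycle around a ridge, then its endpoints are adjacent.
\end{lemma}

\begin{proof}
The four sectors are either all unmarked or all marked. In the first case the claim is clear. In the second their heights differ by at most $2$. So by $(**)$ the three edges are all upper or all lower.

If they are upper, the second coordinate $j$ is constant along the path. Three of the four heights are at least $j+2$. The minimal height is attained at least twice, so the fourth is also at least $j+2$. The required edge exists.

Suppose that they are lower. There is an integer $j$ such that a vertex of the path has second coordinate $j$, $j-1$ or $j-2$ according as its chamber lies on the positive side of none, one or both of the two walls. Use this rule for all four chambers. In the notation of \ref{pattern}, the levels of the four possible lower edges are
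\begin{equation}\label{lower}
h(e_1)-j,\qquad h(e_2)-j,\qquad h(f_1)+1-j,\qquad h(f_2)+1-j .
\end{equation}
Three of these are at most $-2$. Their maximum is attained at least twice, so the fourth is also at most $-2$.
\end{proof}

\begin{prop}\label{embed}
Each component of $\cX$ projects isomorphically onto a full subgraph of $\cZ$.
\end{prop}

\begin{proof}
Otherwise there are two vertices at finite distance at least $2$ whose chambers are equal or adjacent. Choose such a pair at minimal distance and join it by a shortest path.

Suppose that the chambers are equal. The path cannot have length $2$, because the projection is locally injective. If it is longer, deleting its last edge contradicts minimality. So the chambers are adjacent. By minimality the projected path closes up to a simple cycle without chords. By \ref{forest} this is the $4$-cycle around a ridge. By \ref{square} the two vertices are adjacent, a contradiction.
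\end{proof}

\subsection{Finite generation}
Let $\cX^+$ be the graph obtained from $\cX$ by deleting all lower edges.

\begin{prop}\label{fg}
The stabilizer in $G$ of any component of $\cX$ or of $\cX^+$ is finitely generated.
\end{prop}

\begin{proof}
Consider an upper edge of level $\lambda\geq4$ over a sector $e$. By (H2), $e$ is the top of a steep ridge. Going the other way around this ridge, we join the endpoints of the edge by three upper edges. Their levels are $\lambda-2$, $\lambda-1$ and $\lambda-2$.

Consider a lower edge of level $\lambda\leq-4$ over $e$, and take a steep ridge with bottom $e=e_2$. The numbers \eqref{lower} are then $\lambda+2$, $\lambda$, $\lambda+2$, $\lambda+1$. So the endpoints of the edge are joined by three lower edges of levels $\lambda+1$ or $\lambda+2$.

By induction on $|\lambda|$, deleting all edges with $|\lambda|\geq4$ does not change the vertex sets of the components of $\cX$ or of $\cX^+$. The remaining graph has finitely many $G$-orbits of vertices and edges. For vertices this follows from \ref{char}.3, for edges over unmarked sectors from \ref{char}.2, and for the other edges from the bound on their levels.

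An element carrying a vertex of a component into the same component preserves that component. So the stabilizer of a component acts on a connected graph with finite quotient and with finitely generated vertex stabilizers $N_C$.
\end{proof}

\subsection{Proof of Theorem B}
Fix a marked sector $e_0$, with the chamber $C_0$ on its negative side and $C_1$ on its positive side. Add a constant to $h$ so that $h(e_0)=0$. Let $\cY$ be the component of $(C_0,0)$ in $\cX$, and put
$$H=\St_G\cY .$$
This group is finitely generated by \ref{fg}. Let $Y\subset\hn$ be the union of the chambers occurring in $\cY$, and let $\partial Y\subset\sph$ be its ideal boundary. The set $Y$ is a connected $H$-invariant subcomplex.

\begin{prop}\label{limit}
$\La H=\partial Y\neq\sph$.
\end{prop}

\begin{proof}
The vertex $(C_0,0)$ has no edge over $e_0$. By \ref{embed} the chamber $C_1$ does not occur in $\cY$. Its interior contains a hyperplane by \ref{system}. The connected set $Y$ lies on one side of this hyperplane, so $\partial Y\neq\sph$.

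Clearly $\La H\subset\partial Y$. Let $C\subset Y$ be a chamber and let $A\in\cA_C$. The group $\St_GA\cap\ker\chi$ lies in $N_C\subset H$. It is an infinite normal subgroup of a uniform lattice of $A$, so $\partial A\subset\La H$. By cocompactness, every point of $Y$ is at uniformly bounded distance from such a hyperplane, hence from a line with both ends in $\La H$. It follows that $\partial Y\subset\La H$.
\end{proof}

\begin{prop}\label{cocompact}
The space $(\sph\setminus\La H)/H$ is compact.
\end{prop}

\begin{proof}
Every frontier point of $Y$ in $\hn$ lies in a sector $e\subset C$ such that a vertex $(C,j)$ of $\cY$ has no edge over $e$. Such a sector is marked, and $|h(e)-j|\leq1$ by $(**)$. Hence these triples $(C,j,e)$ lie in finitely many $G$-orbits, and therefore in finitely many $H$-orbits. The group $\St_Ge$ acts cocompactly on $e$. By \ref{char}.1 it preserves $C$ and lies in $\ker\chi$, so it lies in $H$. Thus there is a compact set $F\subset Y$ such that $HF$ contains the frontier of $Y$.

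For $\xi\in\sph$ let $\beta_\xi$ be a Busemann function decreasing towards $\xi$. Let $E$ be the set of those $\xi$ for which $\beta_\xi|_Y$ attains its minimum at a point of $F$. This set is closed, since $F$ is compact. If $\xi\in\partial Y$, then by \ref{qc} a ray from a point of $Y$ to $\xi$ stays within $R$ of $Y$, so $\beta_\xi|_Y$ is unbounded below. Hence $E$ is a compact subset of $\sph\setminus\La H$.

If $\xi\notin\partial Y$, then $\beta_\xi|_Y$ tends to $+\infty$ at infinity. So it attains its minimum, necessarily on the frontier of $Y$. Therefore $\xi\in HE$.
\end{proof}

This proves part 1) of Theorem B. Let $H_j$ be the stabilizer of the component of $(C_0,j)$ in $\cX^+$. Then $H_0<H$. By \ref{char}.3 there is $t\in\St_GC_0$ with $\chi(t)>0$.

\begin{prop}\label{hnn}
The sets $t^{-i}\La H_0$ converge to $\sph$. The group $H_0$ is finitely generated and $tH_0t^{-1}\subsetneq H_0$. The corresponding ascending HNN extension $\langle H_0,t\rangle$ has finite index in $\Gamma$.
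\end{prop}

\begin{proof}
Finite generation is \ref{fg}. An element $g\in G$ lies in $H_j$ if and only if $\chi(g)=0$ and some path from $C_0$ to $gC_0$ in $\cZ$ crosses no marked sector of height less than $j+2$. Hence
$$H_{j+1}\subset H_j,\qquad\bigcup_jH_j=\ker\chi,\qquad tH_jt^{-1}=H_{j+\chi(t)} .$$
So $\ker\chi$ is the increasing union of the groups $t^{-i}H_0t^i$. Therefore $\langle H_0,t\rangle=\ker\chi\rtimes\langle t\rangle$ is an ascending HNN extension of $H_0$, and it has finite index in $G$.

The sets $t^{-i}\La H_0$ increase. They are non-empty because $N_{C_0}\subset H_0$, and their union is invariant under the lattice $\langle H_0,t\rangle$. So the union is dense in $\sph$, which proves the convergence. Since $\La H_0\subset\La H\neq\sph$, we cannot have $tH_0t^{-1}=H_0$.
\end{proof}

As $\La H_0\subset\La H$, part 2) of Theorem B follows, and $H$ is not dynamically bounded. Infinitely many distinct translates of the proper closed set $\La H$ have large diameter. So $H$ is not dynamically quasiconvex, and hence not quasiconvex in $\Gamma$ \cite{Bo99}. It contains no parabolic elements, so it is geometrically infinite. Theorem B is proved.\qed

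\begin{quest}
Our proof leaves two points open.

1) Does every lattice in $\Isom\hn$, $n\geq4$, contain a totally degenerate group? We used rational hyperplanes and the anisotropy of $q$ in \ref{arr}, so the argument covers neither non-uniform lattices nor lattices of other types.

2) Can a totally degenerate subgroup of a lattice be finitely presented?
\end{quest}

\end{document}
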